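\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dR}{\mathrm{dR}}
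\newcommand{\DM}{\mathrm{DM}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\dlog}{d\log}

\title{Wrapping, residues, and periods at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the wrapped Fukaya category of a Weinstein manifold has a Calabi--Yau structure which comes from algebraic $K$-theory, modulo the higher $K$-groups of the integers. It follows that any variety homologically mirror to a Weinstein manifold is maximally degenerate at infinity. Its volume form is a rational combination of $d\log$ forms, and the periods of this form are combinations of multiple zeta values and powers of $2\pi i$. In particular, affine spaces, Looijenga interiors with non-torsion period point, Weyl algebras, and generic quantum tori have no Weinstein mirrors.
\end{abstract}

When a dg category $\cS$ is presented as a quotient
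\begin{equation}\label{seq}
0 \to \cK \to \cC \to \cS \to 0
\end{equation}
of a smooth and proper one, the kernel $\cK$ controls the behavior of $\cS$ at infinity \cite{Efimov}. Kuwagaki and Shende \cite{KS} computed the morphisms at infinity, assuming that the Serre functor of $\cC$ preserves $\cK$. They verified this assumption in two settings. One is coherent sheaves on open subvarieties of smooth proper varieties. The other is wrapped Fukaya categories of Weinstein manifolds, where one recovers the Rabinowitz category of \cite{GGV}. According to homological mirror symmetry, these two classes of categories overlap. We ask where: what must a variety look like at infinity, if its coherent sheaves form a wrapped Fukaya category?

The expected answer is that it must be a large complex structure limit, and the Gamma conjecture \cite{KKP, Iritani, AGIS} predicts moreover that its periods are built from zeta values. The general results are much weaker. A wrapped Fukaya category is defined over $\bZ$, and has a presentation \eqref{seq} in which $\cC$ has a full exceptional collection \cite{GP, GPS2}. It is Calabi--Yau \cite{GanatraCY, ST}. Ganatra showed that it has no nonzero proper quotient, so no component of the mirror is smooth and proper \cite{GanatraNP}. Affine space passes all these tests. We will show that mirror symmetry by itself forces maximal degeneracy, and confines the periods to multiple zeta values.

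Throughout, $W$ is a finite type Weinstein manifold of dimension $2n>0$, graded by a trivialization of its canonical bundle, and with any background class in $H^2(W;\bZ/2)$. We write $\Fuk(W)$ for the perfect modules over its wrapped Fukaya category with $\bZ$ coefficients, and $\Fuk(W)_\bC$ for the extension of scalars. A functor is a \emph{localization} if pullback of modules along it is fully faithful. A \emph{Calabi--Yau structure} of dimension $n$ on a smooth category $\cA$ is a class in $HC^-_n(\cA)$ whose image in $HH_n(\cA)=H^0\Hom(\cA^![n],\cA)$ is an isomorphism; here $(-)^!$ is the bimodule dual \cite{BD}.

Let $K$ denote nonconnective $K$-theory. For a $\bZ$-linear category $\cA$, put
$$\Kb(\cA) := K(\cA)\otimes_{K(\bZ)}\bZ.$$
This is a localizing invariant with $\Kb(\bZ)=\bZ$. The Chern character $K\to HC^-$ is multiplicative \cite{BGT}, and the ring map $K(\bZ)\to HC^-(\bZ)$ factors through the connective cover of its target, which is $\bZ$. So the Chern character extends to
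$$\ch\colon \Kb(\cA)\to HC^-(\cA).$$
When $\cA$ is linear over a field, we take $HH$, $HC^-$ and $HP$ over that field.

\begin{theorem}\label{lift}
There is a class $\kappa_W\in \Kb_n(\Fuk(W))$ such that $\ch(\kappa_W)$ is a Calabi--Yau structure of dimension $n$. If $n\le 5$, a nonzero multiple of $\kappa_W$ comes from $K_n(\Fuk(W))$.
\end{theorem}

For a smooth variety $U$ in characteristic zero there are natural multiplicative decompositions \cite{TV}
\begin{equation}\label{hkr}
HC^-(U)=\prod_j R\Gamma(U,\Omega^{\ge j})[2j],\qquad HP(U)=\prod_j R\Gamma_{\dR}(U)[2j].
\end{equation}
The component $j=n$ of a class in $HC^-_n(U)$ is a closed $n$-form. Let $\cZ_k\subset\mathbb{R}$ be the $\bQ$-span of the multiple zeta values of weight $k$. Thus $\cZ_0=\bQ$, $\cZ_1=0$, $\cZ_2=\bQ\pi^2$ and $\cZ_3=\bQ\zeta(3)$.

\begin{theorem}\label{main}
Let $U$ be a smooth connected complex variety, and $\Phi\colon \Fuk(W)_\bC\to\Perf(U)$ a $\bC$-linear exact functor. Let $\omega$ be the closed $n$-form defined by $\ch(\Phi\kappa_W)$.
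\begin{enumerate}
\item The form $\omega$ is a $\bQ$-linear combination of forms $\dlog f_1\wedge\cdots\wedge \dlog f_n$, with $f_i\in\bC(U)^\times$.
\item If $\omega\neq 0$, then in every simple normal crossings compactification of $U$, it has a nonzero iterated residue along an intersection of $n$ boundary components.
\item For every $\gamma\in H_n(U;\bZ)$,
$$\int_\gamma\omega\ \in\sum_{0\le k\le n/2}(2\pi i)^{n-k}\,\cZ_k.$$
In particular, for $n\le 5$ all periods lie in $(2\pi i)^n\bQ$.
\item If $\Phi$ is a localization, then $\dim U=n$ and $\omega$ vanishes nowhere.
\end{enumerate}
\end{theorem}

Say that a reduced separated scheme $Y$ of finite type over $\bC$ \emph{has a Weinstein mirror} if $\Coh(Y)\simeq\Fuk(W)_\bC$ for some $W$. Restriction to an open subset is a localization, so we obtain:

\begin{corollary}\label{mirror}
If $Y$ has a Weinstein mirror, then every connected component of its smooth locus carries a nowhere vanishing top form satisfying (1)--(3).
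\end{corollary}

\begin{remark}
Multiple zeta values of weight at most $7$ are polynomials in ordinary zeta values. So for $n\le 15$, the periods in (3) are polynomials in $2\pi i,\zeta(3),\zeta(5),\zeta(7)$, as the Gamma conjecture requires. The bound $n\le5$ also agrees with it: in the Gamma class, $\zeta(3)$ multiplies $\ch_3(TW)\in H^6(W)$, and $W$ retracts to a complex of dimension $n$. We do not prove the Gamma conjecture, since we do not express the coefficients in (3) through characteristic classes of $W$.
\end{remark}

\begin{remark}
The closest earlier results we know are Lazarev's map from $H^n(W)$ to the Grothendieck group of the wrapped category \cite{Lazarev}, and Shende's description of $H^*(W)\to SH^*(W)$, for polarizable $W$, through the Hochschild homology of tree quivers \cite{Shende}. For closed Calabi--Yau manifolds, Hodge-theoretic consequences of homological mirror symmetry were derived in \cite{GPSh}, by deformation theory over the Novikov field. Our $\kappa_W$ is built from a tower of Lefschetz fibrations. We neither need nor claim that it is independent of the tower, or that $\ch(\kappa_W)$ is the structure of \cite{GanatraCY}.
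\end{remark}

Before the proofs, we look at what the theorems say in some commutative and noncommutative examples.

\begin{example}[Coherent sheaves]
A form as in (1) has logarithmic poles at the boundary of any open set on which it is regular. There is no nonzero logarithmic top form on $\bA^1\times Z$, since the log canonical bundle of $\bP^1\times\overline Z$ has degree $-1$ on a general fiber $\bP^1$. So no variety containing an open subset $\bA^1\times Z$ has a Weinstein mirror. This applies to affine spaces, to $SL_2$, to the cuspidal cubic, and to every normal toric variety other than a torus, such as the resolved conifold.

Part (2) excludes varieties whose boundary has too few corners, such as the complement of a smooth cubic in $\bP^2$. Among the central fibers of Kulikov degenerations of K3 surfaces, it leaves only those of type III.
\end{example}

\begin{example}[Looijenga pairs]
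Let $D$ be an anticanonical cycle of rational curves on a smooth projective rational surface $X$, and put $Y=X\setminus D$. The logarithmic $2$-forms on $Y$ are the multiples of a form $\Omega$ with residues $\pm1$ at the nodes of $D$. The numbers $\exp(\frac{1}{2\pi i}\int_\gamma\Omega)$ are the values of the period point of $(X,D)$ \cite{Friedman}.

Suppose $Y$ has a Weinstein mirror. Then $\omega=c\,\Omega$ with $c\ne0$. Integrating over a small torus near a node gives $c\in\bQ$, and now (3) says that \emph{the period point is torsion}. In the other direction, Hacking and Keating constructed a mirror whenever the period point is trivial \cite{HK}. For instance, the surface
$$Y_q=\{xy=(z-1)(z-q)\}\subset\bC^2\times\bC^\times,\qquad q\neq0,1,$$
can have a Weinstein mirror only if $q$ is a root of unity. This is computed directly in Appendix \ref{surface}.
\end{example}

\begin{example}[Quantizations]
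Let $A$ be a complex Weyl algebra, or the enveloping algebra of a finite dimensional complex Lie algebra. By Quillen's theorem on filtered rings \cite{Quillen}, $K(\bC)\to K(A)$ is an equivalence. Therefore $\Kb_n(A)\to HH_n(A)$ factors through $HH_n(\bC)$, which vanishes for $n>0$. By Theorem \ref{lift} and Lemma \ref{basechange} below, $\Perf(A)$ is not a localization of any $\Fuk(W)_\bC$.

The same holds for the quantum torus
$$A_q=\bC\langle x^{\pm1},y^{\pm1}\rangle/(yx-qxy)$$
when $q$ is not a root of unity; see Appendix \ref{torus}. This algebra does arise from $T^*T^2$ if one twists the coefficients by a class in $H^2(T^2;\bC^\times)$, so it matters that $\Fuk(W)$ is defined over $\bZ$. Weyl algebras and these quantum tori are the standard Calabi--Yau algebras with finite dimensional Hochschild cohomology. We see that they cannot be used to answer the question, recorded in \cite{GanatraNP}, of whether symplectic cohomology can be nonzero and finite dimensional.
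\end{example}

\vspace{2mm}
We turn to the proofs. The class $\kappa_W$ is constructed by induction on dimension, as the class whose residue at infinity is the class of the fiber of a Lefschetz fibration. The obstruction to each step lies in the higher $K$-theory of $\bZ$. That is why we pass to $\Kb$, and it is also the source of the zeta values.

\begin{lemma}\label{basechange}
Let $\cA$ be smooth, and let $p\colon\cA\to\cA'$ be a localization or an extension of scalars. Then $\cA'$ is smooth, and $p$ takes Calabi--Yau structures to Calabi--Yau structures.
\end{lemma}
\begin{proof}
Induction of bimodules along $p$ preserves perfect bimodules and commutes with their duals. By hypothesis it sends the diagonal to the diagonal, so it sends $\cA^!$ to $\cA'^!$. The morphism defined by $p_*\sigma$ is induced from the one defined by $\sigma$.
\end{proof}

The next lemma is the algebra behind the passage from the fiber to the total space. It is close to Seidel's treatment of directed subcategories \cite{SeidelII}, and to the relative Calabi--Yau structures of \cite{BD, Christ}. We need it for an arbitrary Calabi--Yau structure on the fiber, so we include a proof. For a functor $\cB\to\cC$ and an invariant $E$, write $E(\cC,\cB)$ for the cone of $E(\cB)\to E(\cC)$.

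\begin{lemma}\label{step}
Let $\cB$ be smooth over $\bZ$, with a Calabi--Yau structure $\sigma$ of dimension $d\ge0$. Let $\cC$ be proper over $\bZ$, with a full exceptional collection $T_1,\dots,T_m$, ordered so that $\Hom(T_i,T_j)=0$ for $i>j$. Let $f\colon\cB\to\cC$ be a functor, and $g$ its right adjoint on module categories. Assume:
\begin{itemize}
\item $g\colon\Hom(T_i,T_j)\to\Hom(gT_i,gT_j)$ is a quasi-isomorphism for $i<j$;
\item $H^*\Hom(gT_i,gT_i)\cong H^*(S^d;\bZ)$ as rings.
\end{itemize}
Let $\cS$ be the quotient of $\cC$ by the image of $f$. If $\tau\in HC^-_{d+1}(\cC,\cB)$ has boundary $\sigma$, then the image of $\tau$ in $HC^-_{d+1}(\cS)$ is a Calabi--Yau structure.
\end{lemma}
\begin{proof}
We view bimodules as endofunctors of the module category. The bimodule $P=fg$ is induced from the diagonal of $\cB$, so it is perfect, and $\sigma$ induces an isomorphism $P^![d]\cong P$. Let $\epsilon\colon P\to\cC$ be the counit. The class $f_*\sigma\in HH_d(\cC)$ is the composite
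\begin{equation}\label{triangle}
\cC^![d]\xrightarrow{\ \epsilon^!\ }P^![d]\cong P\xrightarrow{\ \epsilon\ }\cC,
\end{equation}
and $\tau$ provides a null-homotopy of it \cite[\S4]{BD}. We claim that this null-homotopy makes \eqref{triangle} an exact triangle.

Since the $T_i$ generate, it is enough to check this after evaluating on $T_i$ and applying $\Hom(-,T_j)$. For a perfect bimodule $Q$ and $x,y\in\cC$, there is an isomorphism
$$\Hom(Q^!x,y)\cong\Hom(Qy,x)^\vee,$$
natural in $Q$, where $\vee$ is the derived $\bZ$-linear dual. Indeed, both sides are exact in $Q$, and for $Q=\Hom(a,-)\otimes b$ both are naturally $\Hom(a,y)\otimes\Hom(b,x)^\vee$. Put
$$A_{ij}=\Hom(T_i,T_j),\qquad B_{ij}=\Hom(PT_i,T_j)=\Hom(gT_i,gT_j).$$
Then \eqref{triangle} becomes
$$A_{ij}\xrightarrow{\ g\ }B_{ij}\cong B_{ji}^\vee[-d]\xrightarrow{\ g^\vee\ }A_{ji}^\vee[-d].$$
If $i<j$, the first map is a quasi-isomorphism and the last term is zero. If $i>j$, the first term is zero and the last map is a quasi-isomorphism. If $i=j$, the first map is the unit $\bZ\to H^*(S^d)$. It is split injective with cone $\bZ[-d]$, and so the last map is split surjective. For any null-homotopy, the resulting map $\bZ[-d]\to A_{ii}^\vee[-d]=\bZ[-d]$ is then surjective on cohomology, hence a quasi-isomorphism. This proves the claim.

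Now induce \eqref{triangle} along $\cC\to\cS$. The outer terms become $\cS^![d]$ and $\cS$, as in Lemma \ref{basechange}, and $P$ becomes zero. By exactness, the null-homotopy becomes an isomorphism $\cS^![d+1]\to\cS$. By naturality, this is the morphism defined by the image of $\tau$ under $HH(\cC,\cB)\to HH(\cS,0)=HH(\cS)$.
\end{proof}

The geometric input consists of the following standard facts. After a deformation, which does not change $\Fuk(W)$, the manifold $W$ is the total space of a Lefschetz fibration whose fiber $F$ is Weinstein of dimension $2n-2$ \cite{GP}. The grading and background class restrict to $F$. Use $F$ as a stop, and let
$$f\colon \cB=\Fuk(F)\to\cC=\Fuk(W,F)$$
be the functor which multiplies a Lagrangian by an arc linking the stop. Then:
\begin{enumerate}
\item[(a)] The quotient of $\cC$ by the image of $f$ is $\Fuk(W)$. This is stop removal, together with generation of $\cB$ by cocores, whose images are the linking disks \cite{GPS2}.
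\item[(b)] The category $\cC$ is proper, and the thimbles $T_1,\dots,T_m$ form a full exceptional collection \cite{GPS2}.
\item[(c)] The right adjoint $g$ sends the thimbles to the vanishing cycles, up to shift and a common monodromy, and identifies the thimbles with the directed subcategory on the vanishing cycles. See \cite{SeidelBook, SeidelII}, and \cite{Sylvan, Jeffs} for the partially wrapped setting.
\end{enumerate}
The vanishing cycles are exact Lagrangian spheres. So (b) and (c) are the hypotheses on $\cC$ and $f$ in Lemma \ref{step}, with $d=n-1$.

\begin{proof}[Proof of Theorem \ref{lift}]
By (b) and additivity, $K(\cC)=K(\bZ)^{m}$. Hence $\Kb(\cC)=\bZ^m$, concentrated in degree zero. Consider the exact sequence
\begin{equation}\label{les}
0=\Kb_n(\cC)\to\Kb_n(\cC,\cB)\xrightarrow{\ \partial\ }\Kb_{n-1}(\cB)\xrightarrow{\ f_*\ }\Kb_{n-1}(\cC).
\end{equation}
We first find $\kappa_F\in\Kb_{n-1}(\cB)$ such that $\ch(\kappa_F)$ is a Calabi--Yau structure and $f_*\kappa_F=0$.

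If $n\ge2$, we take the class given by induction. The last group in \eqref{les} vanishes.

If $n=1$, then $F$ is a finite set and $\cB$ is a product of copies of $\Perf(\bZ)$. The sum of the generators, with any signs, gives a Calabi--Yau structure of dimension zero. Since the grading comes from a trivialization of the canonical bundle, graded curves in $W$ are oriented, and Euler characteristics of Floer complexes are intersection numbers, up to an overall sign. Choose the generators so that their linking arcs follow the boundary orientation of $W$, and let $\kappa_F$ be their sum. After wrapping, these arcs together run once along $\partial W$. They meet each end of the arc $T_i$ once, with opposite signs at the two ends. Thus $\chi(f_*\kappa_F,T_i)=0$ for all $i$. The Euler form of $\cC$ is unimodular, so $f_*\kappa_F=0$.

In either case there is a unique $\tau\in\Kb_n(\cC,\cB)$ with $\partial\tau=\kappa_F$. Using (a), define $\kappa_W$ to be its image in $\Kb_n(\Fuk(W))$. By Lemma \ref{step}, applied to $\ch(\tau)$, the class $\ch(\kappa_W)$ is a Calabi--Yau structure.

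Finally let $n\le5$. By induction, a nonzero multiple of $\kappa_F$ lifts to $K_{n-1}(\cB)$. The image of the lift in $K_{n-1}(\cC)=K_{n-1}(\bZ)^m$ is zero if $n=1$. Otherwise it is torsion, because $K_j(\bZ)\otimes\bQ=0$ for $1\le j\le4$ \cite{Borel}. So a further multiple lifts to $K_n(\cC,\cB)$. As $\partial$ is injective in \eqref{les}, this lift maps to the corresponding multiple of $\tau$.
\end{proof}

From here on there is no symplectic geometry. Fix a smooth connected complex variety $U$ and any class $\kappa\in\Kb_n(U)$, and let $\omega$ be the closed $n$-form defined by $\ch(\kappa)$.

\begin{lemma}\label{log}
The form $\omega$ has logarithmic poles on every simple normal crossings compactification $X=U\sqcup D$.
\end{lemma}
\begin{proof}
Since $\Omega^n_X(\log D)$ is locally free, it suffices to check at the generic point of each component of $D$. The completed local ring there is $\widehat\cO\cong k[[t]]$ as a $\bC$-algebra, where $k$ is the function field of the component and $t$ is a local equation for it. Quillen's localization sequence \cite{Quillen} reads
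$$K(k)\to K(k[[t]])\to K(k((t))).$$
Its boundary map sends $\{t\}\cdot x$ to $\pm x$, for $x\in K_*(k)$. So restriction and multiplication by $\{t\}$ give an equivalence of $K(\bZ)$-modules
$$K(k[[t]])\oplus K(k)[1]\xrightarrow{\ \sim\ }K(k((t))).$$
Tensoring with $\bZ$, we can write the image of $\kappa$ in $\Kb_n(k((t)))$ as $\kappa_0+\{t\}\cdot\kappa_1$, with $\kappa_0\in\Kb_n(k[[t]])$ and $\kappa_1\in\Kb_{n-1}(k)$.

Apply $\ch$, and pass from Hochschild homology to continuous differential forms. The class $\{t\}$ goes to $\pm\dlog t$. We get
$$\omega\in(\Omega^n_X\otimes\widehat\cO)+\dlog t\wedge(\Omega_X^{n-1}\otimes\widehat\cO),$$
as required.
\end{proof}

We recall what we need about motives, always with rational coefficients. The category $\DM(B)$ of motives over a base $B$ is a full subcategory of the rational motivic spectra, closed under colimits. The spectrum $\mathbf{K}_B$ representing $K$-theory of smooth $B$-schemes, for $B$ regular, is stable under base change and satisfies
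\begin{equation}\label{adams}
\mathbf{K}_B\otimes\bQ=\bigoplus_{j\in\bZ}\bQ(j)[2j].
\end{equation}
Over a field of characteristic zero, de Rham cohomology is represented by an object $\mathbf{H}_{\dR}$ of $\DM$. For all this see \cite{CD}.

Let $\MT(\bZ)\subset\DM(\bQ)$ be the abelian category of mixed Tate motives over $\bZ$ \cite{DG}. Each of its objects has a finite weight filtration $W_\bullet$, with $\gr^W_{2j}$ a sum of copies of $\bQ(-j)$. Its de Rham realization is graded over $\bQ$, the piece of degree $j$ being $F^j\cap W_{2j}$. An object in the thick subcategory of $\DM(\bZ)$ generated by the $\bQ(j)$ restricts over $\bQ$ to a finite sum of shifts of objects of $\MT(\bZ)$. This holds because its cohomology objects are unramified \cite{Scholbach}, and there are no Ext groups of degree $\ge2$ between mixed Tate motives over $\bQ$ \cite{DG}.

\begin{lemma}\label{tate}
There exist $N\in\MT(\bZ)$, a morphism $\phi\colon M(U)\to N_\bC[n]$ in $\DM(\bC)$, and a $\bQ$-linear functional $\lambda$ on $N_{\dR}$, such that $[\omega]=\phi^*\lambda$ in $H^n_{\dR}(U)$.
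\end{lemma}
\begin{proof}
For $B=\bZ,\bQ,\bC$, put $\overline{\mathbf K}_B=\mathbf{K}_B\otimes_{K(\bZ)}\bZ$. Smooth varieties are compact in the motivic stable category, so this spectrum represents $\Kb$. It is stable under base change. It is a colimit of shifts of copies of $\mathbf K_B$. By \eqref{adams}, $\overline{\mathbf K}_\bZ\otimes\bQ$ is therefore a filtered colimit of objects $N^\alpha$ in the thick subcategory of $\DM(\bZ)$ generated by the $\bQ(j)$.

On smooth varieties over $B=\bQ$ or $\bC$, both $\Kb$ and $HP$ are $\bA^1$-invariant Nisnevich sheaves of modules over $K$, and satisfy the projective line formula. The Bott element thus promotes $\ch\colon\Kb\to HP$ to a morphism of motivic spectra. By \eqref{hkr} its target is $\prod_j\mathbf H_{\dR}[2j]$. Projecting to the factor $j=n$ and shifting, we obtain
$$c_B\colon\overline{\mathbf K}_B[-n]\otimes\bQ\to\mathbf H_{\dR}[n].$$
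By naturality of the Chern character, $c_\bC$ is obtained from $c_\bQ$ by extending scalars.

The class $\kappa$ is a morphism $M(U)\to\overline{\mathbf K}_\bC[-n]\otimes\bQ$, and its composite with $c_\bC$ is $[\omega]$. Since $M(U)$ is compact, this morphism factors through some $N^\alpha_\bC[-n]$. Over $\bQ$, write $N^\alpha[-n]=\bigoplus_iN_i[i]$ with $N_i\in\MT(\bZ)$. The realization of each $N_i$ is concentrated in degree zero, so $c_\bQ$ vanishes on the summands with $i\neq n$. Take $N=N_n$, and let $\lambda$ be the restriction of $c_\bQ$.
\end{proof}

We will use Brown's theorem on $\MT(\bZ)$ in the following graded form \cite{Brown, DeligneB}. Let $H\in\MT(\bZ)$ have weights $\ge 2a$, and let $\mu\in H_{\dR}$ be a rational class of degree $n$. Then the pairing of $\mu$ with any rational functional on the Betti realization of $H$ lies in
\begin{equation}\label{brown}
\sum_{0\le k\le n-a}(2\pi i)^{n-k}\cZ_k.
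\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemmas \ref{log} and \ref{tate} to $\kappa=\Phi\kappa_W$. We use the following facts from \cite{DeligneH}. Logarithmic $n$-forms inject into $H^n(U;\bC)$, with image $F^n$. The weights of $H^n(U)$ lie between $n$ and $2n$. The quotient $\gr^W_{2n}H^n(U)$ is detected by $n$-fold residues.

The map $\phi^*\colon N^\vee\to H^n(U)$ on realizations is a morphism of mixed Hodge structures \cite{Huber}. It therefore respects Deligne's bigrading $I^{p,q}$. Decompose $\lambda=\sum_j\lambda_j$ according to the grading of $N^\vee_{\dR}$. Each $\lambda_j$ is rational, and $\phi^*\lambda_j\in I^{j,j}$. By Lemma \ref{log}, $[\omega]$ lies in $F^n=\bigoplus_qI^{n,q}$. Hence
\begin{equation}\label{top}
[\omega]=\phi^*\lambda_n\in I^{n,n}.
\end{equation}
If $\omega\ne0$, then $[\omega]\neq0$, and by \eqref{top} its image in $\gr_{2n}^WH^n(U)$ is nonzero. This proves (2).

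Since $W_{n-1}H^n(U)=0$, the map $\phi^*$ factors through $H=N^\vee/W_{n-1}N^\vee$. This is an object of $\MT(\bZ)$ with weights $\ge2\lceil n/2\rceil$. By \eqref{top}, the period $\int_\gamma\omega$ is the pairing of the image of $\lambda_n$ in $H_{\dR}$ with the rational functional defined by $\gamma$. Now (3) follows from \eqref{brown}, with $a=\lceil n/2\rceil$. When $n\le5$ only $k\le2$ occur, and $\cZ_k\subset(2\pi i)^k\bQ$ for these $k$.

For (1), let $E=\bC(U)$. As $U'$ ranges over the nonempty open subsets of $U$,
$$\varinjlim_{U'}\Hom(M(U'),\bQ(j)[n])=H^n(E,\bQ(j)).$$
This group is zero for $j<n$, and is the Milnor $K$-group $K_n^M(E)\otimes\bQ$ for $j=n$ \cite[Theorems 3.6 and 5.1]{MVW}. The motive $N/W_{-2n}N$ is an extension of $\bQ(j)$'s with $j<n$. So on a small enough $U'$, the morphism $\phi$ factors through $W_{-2n}N_\bC[n]$. On $W_{-2n}N$, the functional $\lambda_n$ is the composite of the projection to $\gr^W_{-2n}N\cong\bQ(n)^r$ with a rational functional. By \eqref{top}, $[\omega]|_{U'}$ is thus the de Rham realization of an element of $H^n(U',\bQ(n))$.

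After shrinking $U'$ again, this element is a rational combination of symbols $\{f_1,\dots,f_n\}$ of units on $U'$. Its realization is, up to sign, the class of the corresponding combination $\eta$ of the forms $\dlog f_1\wedge\cdots\wedge\dlog f_n$. The form $\eta$ is logarithmic on $U'$, and so is $\omega$, by Lemma \ref{log} for $U'$. They have the same cohomology class, so they are equal.

For (4), Theorem \ref{lift} and Lemma \ref{basechange} show that $\ch(\Phi\kappa_W)$ is a Calabi--Yau structure of dimension $n$ on $\Perf(U)$. If $e=\dim U$, the dual of the diagonal bimodule is $\Delta_*(\Omega_U^e)^{-1}[-e]$. Its shift by $n$ can be isomorphic to $\Delta_*\cO_U$ only if $e=n$. In that case $HH_n(U)=H^0(U,\Omega^n)$, and the morphism defined by our class is contraction with $\omega$. It is an isomorphism exactly when $\omega$ has no zeros.
\end{proof}

\begin{remark}
A singular mirror $Y$ has periods which are not visible on its smooth locus, and these are constrained too. Suppose $Y$ is closed in a smooth variety $Z$, and push $\kappa_W$ forward to the category of perfect complexes on $Z$ supported on $Y$. The proof of Lemma \ref{tate} applies with $M(U)$ replaced by the cone of $M(Z\setminus Y)\to M(Z)$, and with any factor in \eqref{hkr}. So every component of the Chern character in $H^*_Y(Z;\bC)\cong H_*^{BM}(Y;\bC)$ is the image of a rational de Rham class on an object of $\MT(\bZ)$. By \eqref{brown}, its periods are $\bQ[(2\pi i)^{\pm1}]$-linear combinations of multiple zeta values.
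\end{remark}

\appendix

\section{The periods of $xy=(z-1)(z-q)$}\label{surface}

The form $\Omega=\dlog x\wedge\dlog z$ extends to a volume form on $Y_q$. The open subset $\{x\ne0\}$ is the torus with coordinates $x,z$, and every logarithmic $2$-form on this torus is a constant multiple of $\Omega$. So if $Y_q$ has a Weinstein mirror, the form of Corollary \ref{mirror} is $c\,\Omega$ for some $c\neq0$.

The integral of $\Omega$ over the torus $|x|=|z|=1$ is $\pm(2\pi i)^2$. Now choose an embedded path from $1$ to $q$ in $\bC^\times$. The circles $|x|=|y|$ over the points of this path shrink at its two ends, and sweep out a sphere $S\subset Y_q$. Integrating first over the circles,
$$\int_S\Omega=\pm2\pi i\int_1^q\frac{dz}{z}=\pm2\pi i\log q.$$
By Theorem \ref{main}(3), both $c\,(2\pi i)^2$ and $c\cdot2\pi i\log q$ lie in $(2\pi i)^2\bQ$. Hence $\log q\in2\pi i\,\bQ$.

\section{$K_2(A_q)\to HH_2(A_q)$}\label{torus}

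Let $q\in\bC^\times$ have infinite order, and suppose $\Perf(A_q)$ is a localization of $\Fuk(W)_\bC$. The Koszul resolution of the diagonal shows that $A_q^!$ is concentrated in degree $2$. So $n=2$, and by Theorem \ref{lift} and Lemma \ref{basechange} the map $K_2(A_q)\to HH_2(A_q)$ is nonzero. We show that in fact it vanishes.

Write $A_q=R[y^{\pm1};s]$, with $R=\bC[x^{\pm1}]$ and $s(x)=qx$. Since $s$ becomes inner in $A_q$, for each localizing invariant $E$ there is a map
$$C_E:=\Cone\big(1-s\colon E(R)\to E(R)\big)\to E(A_q),$$
natural in $E$. For $E=K$ it is an equivalence, because $R$ is regular \cite{Grayson}. So it suffices to show that $\pi_2C_K\to\pi_2C_{HH}$ is zero.

The boundary of an element of $\pi_2C_K$ is an $s$-invariant element of $K_1(R)=\bC^\times\times x^{\bZ}$. As $q$ has infinite order, it is a constant $a\in\bC^\times$. Its image in $HH_1(R)$ is $\dlog a=0$. But $HH_2(R)=0$, so the boundary map $\pi_2C_{HH}\to HH_1(R)$ is injective. This gives the claim.

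\end{document}
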